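\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\BA{{\mathbb A}}
\newcommand\BC{{\mathbb C}}
\newcommand\BQ{{\mathbb Q}}
\newcommand\BZ{{\mathbb Z}}
\newcommand\BE{{\mathbb E}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fn{{\mathfrak n}}
\newcommand\CG{{\mathcal G}}
\newcommand\CZ{{\mathcal Z}}
\newcommand\CF{{\mathcal F}}
\newcommand\CX{{\mathcal X}}
\newcommand\CN{{\mathcal N}}
\newcommand\Gad{{\overline G}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
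\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}

\title[Products of automorphic forms]{Products of automorphic forms and rings of modular forms of all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected simple group over a number field. We prove a local--global principle for the integral of a product of $m$ prescribed cuspidal representations of $G$, valid once $m$ exceeds a constant depending only on $G$. As a consequence, on any Shimura variety, products of $m$ rational translates of a single nonconstant cusp form span all cusp forms of the resulting weight and central character, of every level. When the variety is compact, the relations among these translates are also generated in bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

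Let $\Gamma\subset SL_2(\BZ)$ be a congruence subgroup and let $M(\Gamma)$ be its graded {\bf ring of modular forms}. By viewing $M(\Gamma)$ as the log canonical or log spin canonical ring of a stacky curve, Voight and Zureick-Brown \cite{vzb} and Landesman, Ruhm and Zhang \cite{lrz} show that it has generators in weight at most $6$ and relations in weight at most $12$. These bounds do not depend on the level. The number of generators does, and one would like a single source of generators that serves all levels at once.

For $SL_2$, Eisenstein series provide such a source. Following Kohnen--Zagier \cite{kz} and Borisov--Gunnells \cite{bg}, Khuri-Makdisi \cite{km} proved that for $N\ge3$ the Eisenstein series of weight one on $\Gamma(N)$ generate all forms of weight at least two. Westerholt-Raum \cite{raum}, Dickson--Neururer \cite{dn} and Raum--Xia \cite{rx} obtained spanning theorems with two Eisenstein factors. These arguments rest on Rankin--Selberg unfolding and nonvanishing of $L$-values. They do not apply to products of cusp forms, or to compact quotients such as Shimura curves, a case raised in \cite{km}.

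We show that any nonconstant cusp form can serve as the source, on every Shimura variety. By duality, this is a question about the nonvanishing of integrals of products, which we treat for general simple groups.

Let $G$ be a simply connected, absolutely almost simple group over a number field $F$, with center $Z$. Write $G_v=G(F_v)$ and $X=G(F)\backslash G(\BA)$. We call a place $v$ {\bf compact} if $G_v$ is compact, and {\bf Hermitian} if $v$ is real and $G_v$ is noncompact with Hermitian symmetric space. These finitely many places are {\bf rigid}, and all others are {\bf flexible}. A cuspidal representation means an irreducible subspace of $L^2_{\mathrm{cusp}}(X)$, which is all of $L^2(X)$ when $X$ is compact.

\begin{thm}
\label{thm:main}
Suppose that the order of $Z$ is not divisible by $8$. There is an integer $m_0=m_0(G)$ with the following property. Let $\pi_1,\dots,\pi_m$ be nontrivial cuspidal representations, with $m\ge m_0$. Assume that
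\begin{enumerate}
\item[(i)] the product of their central characters is trivial, and
\item[(ii)] at each rigid place $v$ there are smooth vectors $e_{i,v}\in\pi_{i,v}$ with
\[
\int_{G_v}\prod_{i=1}^m\langle\pi_{i,v}(g)e_{i,v},e_{i,v}\rangle\,dg\ne0 .
\]
\end{enumerate}
Then there are smooth vectors $\phi_i\in\pi_i$ with $\int_X\phi_1\cdots\phi_m\neq0$.
\end{thm}

\begin{rem}
Condition (i) is necessary. So is condition (ii) at a compact place, where it says that $\bigotimes_i\pi_{i,v}$ has a nonzero invariant vector. Hence the theorem is an exact criterion when $G$ has no Hermitian place. At Hermitian places we prove only sufficiency. The hypothesis on $Z$ excludes only type $A_{8r-1}$. Theorem~\ref{thm:general} covers that type too, after allowing for finitely many extra symmetries of Grunwald--Wang kind.
\end{rem}

For $GL_2$ and $m=3$, the integral is governed by a central $L$-value, by Harris--Kudla \cite{hk} and Ichino \cite{ichino}. Theorem~\ref{thm:main} says that no global obstruction of this sort survives for large $m$. The method of Burger and Sarnak \cite{bs} finds \emph{some} constituent of a product with prescribed local behavior, whereas here every representation is prescribed. A local analogue, with an unbounded number of factors, is due to Repka \cite{repka}.

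We now return to modular forms. Suppose that $F$ is totally real, every real place is rigid, and some real place is Hermitian. The congruence subgroups of $G(F)$ then define a connected Shimura variety. Let $\CZ$ be the compact group generated by $Z(\BA)$ and the compact factors $G_v$; in type $A_{8r-1}$ it may have to be enlarged by a finite amount, as in Lemma~\ref{lem:center}. We say that a modular form has {\bf central character} $\omega$ if $\CZ$ acts on it by the character $\omega$. Let $S_\chi(\omega)$ be the space of holomorphic cusp forms of scalar weight $\chi$ and central character $\omega$, on all congruence subgroups together. Let $\langle f\rangle$ be the span of the translates $f|\gamma$ with $\gamma\in G(F)$.

\begin{thm}
\label{thm:modular}
There is an integer $m_0=m_0(G)$ such that, for $m\ge m_0$ and any nonconstant forms $f_i\in S_{\chi_i}(\omega_i)$,
\[
\langle f_1\rangle\langle f_2\rangle\cdots\langle f_m\rangle=S_{\chi_1\cdots\chi_m}(\omega_1\cdots\omega_m).
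\]
\end{thm}

\begin{cor}
\label{cor:relations}
Suppose also that $X$ is compact. There is an integer $m_1=m_1(G)$ such that, for every nonconstant $f\in S_\chi(\omega)$, the kernel of
\[
\Sym\langle f\rangle\longrightarrow\bigoplus_{j\ge0}S_{\chi^j}(\omega^j)
\]
is generated in degrees at most $m_1$, and the map is onto in all degrees $j\ge m_1$.
\end{cor}

The idea of the proof is to build an approximate delta function on $X$ out of a bounded number of factors, first at one prime and then at one more place at a time. A single form yields a kernel that separates very close points. A product of kernels at boundedly many scales is large only on a sparse set, and a closing lemma shows that after an averaging only Hecke translates of the base point remain.

The deep input is property $(\tau)$, used through the equidistribution of Hecke points as in Clozel--Oh--Ullmo \cite{cou}. The closing lemma is modeled on those of \cite{emv,lmw}. The local scaling limits are an elementary form of the wave front set of Howe \cite{howe} and the orbit method of Nelson--Venkatesh \cite{nv}.

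Section~\ref{sec:background} gives background and Section~\ref{sec:examples} gives examples. Section~\ref{sec:local} contains the local lemmas. The base case of the induction is in Section~\ref{sec:one}, and the inductive step and Theorem~\ref{thm:main} are in Section~\ref{sec:adding}. Section~\ref{sec:modular} treats modular forms, and Section~\ref{sec:further} lists some questions.

\section{Background}
\label{sec:background}

Let $\Gad=G/Z$, let $\fg$ be the Lie algebra, and put $D=\dim\fg$. The letters $A$ and $\delta$ denote large and small positive constants that depend only on $G/F$ and may change from line to line. Constants with subscripts are fixed. Implied constants may also depend on the given forms, places and compact sets, but not on the parameter $n$ or on variable points and group elements. The symbol $\BE$ denotes an average for normalized Haar or counting measure, and $X$ has measure one.

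\subsection{Heights}
Fix an $F$-basis of $\fg$. The normalized absolute value of $F_v$ gives a maximum norm on $\fg_v$ and an operator norm $\|\cdot\|_v$ on $\End\fg_v$. We view $\Gad$ as a closed subvariety of $\End\fg$, and measure elements of $G$ by their images in $\Gad$. For adelic $g$, put $\|g\|=\prod_v\|g\|_v$. Then $\|g\|_v\ge1$, the norm is submultiplicative, and $\|g^{-1}\|\ll\|g\|^A$. For $x\in X$, let $\hgt(x)$ be the infimum of $\|g\|$ over its representatives $g\in G(\BA)$.

The height of $z\in F$ is $H(z)=\prod_v\max(1,|z|_v)$. We use two standard facts:
\begin{gather}
\#\{\tau\in\Gad(F):\|\tau\|\le B\}\ll B^A,\label{eq:count}\\
|z|_v\ge H(z)^{-1}\quad\text{for all }z\in F^\times.\label{eq:liouville}
\end{gather}

\subsection{The extended adelic group}
The closing lemma produces elements of $\Gad(F)$ that need not lift to $G(F)$. To accommodate them we use Deligne's construction \cite{deligne},
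\[
\CG=\bigl(G(\BA)\rtimes\Gad(F)\bigr)/\{(\gamma^{-1},\Ad\gamma):\gamma\in G(F)\}.
\]
It contains $G(\BA)/Z(F)$ as an open normal subgroup, with quotient $\Gad(F)/\Ad G(F)\subset H^1(F,Z)$. It contains $\Gad(F)$ as a lattice, and $X=\Gad(F)\backslash\CG$. Thus right translation $R$ on $L^2(X)$ extends to $\CG$.

Each $T\in\CG$ has an image $(T_v)_v\in\Gad(\BA)$, which defines $\|T\|$. The set $\{\|T\|\le B\}$ maps to $X$ with fibers of size $\ll B^A$, by \eqref{eq:count}. Hence
\begin{equation}
\label{eq:volume}
\operatorname{vol}\{T\in\CG:\|T\|\le B\}\ll B^A .
\end{equation}

For a set $S$ of places, put $\CG^S=\{T:T_v=1\text{ for all }v\in S\}$. This group commutes with $G_v$ for $v\in S$. If $S$ is finite, then $\CG^S\times\prod_{v\in S}G_v\to\CG$ has finite kernel and open image. So $\|T\|^{-A}$ is integrable on $\CG^S$, with $A$ independent of $S$. Let $\CF$ be the set of flexible places, and define $\CZ=\CG^S$ with $S$ the set of all noncompact places.

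\begin{lem}
\label{lem:center}
We have $\CG^\CF=\CZ\cdot\prod_{v\ \mathrm{Hermitian}}G_v$. The group $\CZ$ contains the image of $Z(\BA)\prod_{v\ \mathrm{compact}}G_v$ with finite index, and equals it if $8\nmid|Z|$.
\end{lem}

\begin{proof}
The class in $H^1(F,Z)$ of $T\in\CG^\CF$ is trivial at almost all places. Let $E/F$ be the splitting field of $Z$. By Chebotarev's theorem, the class comes from the finite group $H^1(\Gal(E/F),Z)$ and vanishes on every cyclic subgroup. In particular it is trivial at the real places, so $T_v\in\Ad G_v$ there. This proves the first two claims.

If $8\nmid|Z|$, each primary component of $Z$ is cyclic of odd order, cyclic of order $2$ or $4$, or $(\BZ/2)^2$. Its automorphism group has cyclic Sylow subgroups. Applying the above to each component, restriction and corestriction show that the class is trivial.
\end{proof}

\subsection{Decay of matrix coefficients}
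Let $L^2_0(X)$ be the space of functions of mean zero. In Sections \ref{sec:background}--\ref{sec:adding}, a {\bf cusp form} is a nonzero smooth vector of $L^2_{\mathrm{cusp}}(X)\cap L^2_0(X)$; this includes invariance under a compact open subgroup of $G(\BA_f)$. Cusp forms and their derivatives are rapidly decreasing \cite[I.2]{mw}. In particular they are bounded, and $|\phi(x)|\ll\hgt(x)^{-1}$. Put
\[
\Phi_\phi(T)=\langle R(T)\phi,\phi\rangle\qquad(T\in\CG).
\]
We use property $(\tau)$ in the following two forms.

\begin{thm}
\label{thm:tau}
\begin{enumerate}
\item[(a)] For a cusp form $\phi$ and $g\in G(\BA)$, we have $|\Phi_\phi(g)|\ll\|g\|^{-\delta}$.
\item[(b)] For each noncompact place $v$ there is $\delta_v>0$ as follows. If $f_1,f_2\in L^2_0(X)$ span spaces of dimensions $d_1,d_2<\infty$ under a fixed good maximal compact subgroup of $G_v$, then for $g\in G_v$,
\[
|\langle R(g)f_1,f_2\rangle|\ll\|g\|^{-\delta_v}(d_1d_2)^{A}\|f_1\|_2\|f_2\|_2 .
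\]
\end{enumerate}
\end{thm}

Part (a) is due to Gorodnik, Maucourant and Oh \cite[Theorem 1.11 and \S3]{gmo}; one passes to smooth vectors by summing over archimedean types. Part (b) combines Clozel's theorem \cite{clozel} with \cite{chh}; see also \cite[\S4]{emmv}. We use (b) only at the archimedean places and at one fixed finite place.

\begin{lem}
\label{lem:decay}
For a cusp form $\phi$ and all $T\in\CG$, we have $|\Phi_\phi(T)|\ll\|T\|^{-\delta}$.
\end{lem}

\begin{proof}
Choose a compact open subgroup $U=\prod U_v\subset G(\BA_f)$ fixing $\phi$. Put $U'=TUT^{-1}$ and $\iota=[U':U\cap U']$. Since $U'$ fixes $R(T)\phi$, Cauchy--Schwarz and Theorem~\ref{thm:tau}(a) give
\[
|\Phi_\phi(T)|^2\ll\BE_{u\in U'}\Phi_\phi(u)\ll\BE_{u\in U'}\|u\|^{-\delta}.
\]
By \eqref{eq:volume}, the elements of $G(\BA_f)$ of norm at most $B$ lie in $\ll B^A$ cosets of $U$. Each coset meets $U'$ in measure at most $1/\iota$. Taking $B$ to be a small power of $\iota$ gives $|\Phi_\phi(T)|\ll\iota^{-\delta}$.

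We claim that $[U_v:U_v\cap T_v^{-1}U_vT_v]\ge c_v\|T\|_v$ for finite $v$, where $c_v>0$ and $c_v=1$ for almost all $v$. This is clear if $v$ is compact. Otherwise, the Cartan decomposition of $\Gad(F_v)$ reduces us to the case that $T_v$ lies in a maximal split torus. Then $\|T\|_v\asymp|\beta(T_v)|_v$ for some root $\beta$. For $Y$ in the root space, conjugation sends $\exp(zY)$ to $\exp(\beta(T_v)zY)$, so this one-parameter subgroup contributes an index $\gg|\beta(T_v)|_v$. For almost all $v$, the group $U_v$ is hyperspecial and all the comparison constants are $1$. Hence $|\Phi_\phi(T)|\ll\prod_{v<\infty}\|T\|_v^{-\delta}$.

For archimedean $v$, write $T=gT'$ with $g\in G_v$ and $T'_v$ in a fixed finite set. The $L^2$ Sobolev norms of $R(T')\phi$ at $v$ are bounded independently of $T$. Summing Theorem~\ref{thm:tau}(b) over types gives $|\Phi_\phi(T)|\ll\|T\|_v^{-\delta}$. Now take the geometric mean of these finitely many bounds.
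\end{proof}

A cusp form $\phi$ is {\bf pure} if its closed $G_v$-span is irreducible for every flexible $v$. Smooth pure tensors in a nontrivial cuspidal representation are pure, as are translates of pure forms. If $\phi$ is pure and $v$ is flexible, Schur's lemma gives
\begin{equation}
\label{eq:factor}
\Phi_\phi(Tg)=\Phi_\phi(T)\,\Phi_\phi(g)/\|\phi\|_2^2\qquad(T\in\CG^{\{v\}},\ g\in G_v).
\end{equation}

\subsection{Small values of polynomials}

\begin{lem}
\label{lem:sublevel}
Let $v$ be noncompact and let $\Omega\subset G_v$ be compact with nonempty interior. Let $p$ be a nonzero function on $G_v$, with values in $F_v$ or $\End\fg_v$, given by polynomials of degree at most two in the entries of $\Ad(k)^{\pm1}$. For $\lambda>0$, the set
\[
\{k\in\Omega:\|p(k)\|\le\lambda\sup\nolimits_\Omega\|p\|\}
\]
has measure $\ll\lambda^\delta$, uniformly in $p$, with $\delta$ independent of $v$. The same holds on $G_v\times G_v$.
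\end{lem}

\begin{proof}
The nilpotent elements span a nonzero ideal of $\fg_v$, so $\fg_v$ has a basis $Y_1,\dots,Y_D$ of nilpotents. Cover $\Omega$ by finitely many charts $z\mapsto k_0\prod_i\exp(z_iY_i)$. In these charts $p$ is a polynomial of degree bounded in terms of $D$. By Zariski density, the suprema over the charts and over $\Omega$ are equivalent norms on the finite-dimensional space of such $p$. A polynomial of degree at most $e$ in $d$ real or $p$-adic variables is at most $\lambda$ times its supremum on a proportion $O(\lambda^{1/de})$ of any ball \cite[Lemma 2.4]{kt}. This proves the lemma, taking real and imaginary parts when $v$ is complex.
\end{proof}

\section{Examples}
\label{sec:examples}

\begin{example}
For $G=Sp_{2g}$ over $\BQ$ we have $\CZ=Z(\BA)/Z(\BQ)$, and forms on $\Gamma_0(N)$ have trivial central character. Take $g=2$ and Igusa's cusp form $\chi_{10}$. By Theorem~\ref{thm:modular}, for all $m\ge m_0$ and all $N$, every cusp form of weight $10m$ on $\Gamma_0(N)$ is a linear combination of products $(\chi_{10}|\gamma_1)\cdots(\chi_{10}|\gamma_m)$ with $\gamma_i\in Sp_4(\BQ)$.
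\end{example}

\begin{example}
Let $G$ be the norm one group of an indefinite quaternion division algebra over $\BQ$. Let $f$ be a nonzero form of weight $k>0$ for a maximal order. For $m\ge m_0$, every form of weight $mk$ for every Eichler order is a homogeneous polynomial of degree $m$ in translates of $f$. The constant $m_0$ does not depend on $f$, $k$ or the order.
\end{example}

\begin{example}
Split groups of type $G_2$, $F_4$ and $E_8$ have trivial center and no rigid places. For these groups, any $m_0$ or more cuspidal representations contain vectors whose product has nonzero integral. In contrast, a product of holomorphic discrete series vectors for $SL_2$ has positive weight, and hence integral zero. So some condition at Hermitian places is needed for every $m$.
\end{example}

\section{Local Lemmas}
\label{sec:local}

Fix a flexible place $v$ and $\varpi\in F_v$ with $0<|\varpi|<1$. Let $\alpha$ be the highest relative root of $G_v$, and let $\fn\subset\fg_v$ be its root space, an abelian subalgebra. The coroot $\alpha^\vee$ is a cocharacter defined over $F_v$ \cite[\S7]{bt}. It has weight $2$ on $\fn$ and weight at most $1$ on the other root spaces. Put $a=\alpha^\vee(\varpi)$. Then
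\begin{equation}
\label{eq:pr}
\varpi^{2n}\Ad(a^{-n})\longrightarrow\pr\qquad(n\to\infty),
\end{equation}
where $\pr$ is the projection onto $\fn$. For $g\in\Gad(F_v)$, put
\[
\Lambda_n(g)=1+|\varpi|^{-2n}\|g-1\|_v .
\]
Let $\Omega\subset G_v$ be compact with nonempty interior, and open if $v$ is finite. The exponents in this section do not depend on $v$.

\subsection{Concentrating a matrix coefficient}

\begin{lem}
\label{lem:conjugate}
For all $g\in\Gad(F_v)$, we have $\|a^{-n}k^{-1}gka^n\|_v\gg\Lambda_n(g)^{1/4}$ for all $k\in\Omega$ outside a set of measure $\ll\Lambda_n(g)^{-\delta}$.
\end{lem}

\begin{proof}
For $M\in\End\fg_v$ and $e\in\{1,2\}$, let $p_e(M,k)$ be the component of $k^{-1}Mk$ in the $\alpha^\vee$-weights $\ge e$. Put $N_e(M)=\sup_{k\in\Omega}\|p_e(M,k)\|$. We have $\|a^{-n}k^{-1}Mka^n\|\gg|\varpi|^{-en}\|p_e(M,k)\|$. Lemma~\ref{lem:sublevel} therefore gives, with $\Lambda=|\varpi|^{-en}N_e(g)$,
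\[
\|a^{-n}k^{-1}gka^n\|_v\gg(1+\Lambda)^{1/2}
\]
outside a set of measure $\ll(1+\Lambda)^{-\delta}$. It suffices to show $1+\Lambda\gg\Lambda_n(g)^{1/2}$ for one choice of $e$.

Since $\fg_v$ is simple, $N_2$ is a norm on $\ad\fg_v$. For $g$ in a small fixed neighborhood of $1$, we have $g-1=\ad Y+O(\|Y\|^2)$ for some small $Y$. Hence $N_2(g)=N_2(g-1)\gg\|g-1\|_v$, and $e=2$ works.

If $N_1(M)=0$, then $\alpha^\vee$ has no positive weight on the $G$-span of $M$. It then acts trivially on this span, hence so does $G$, and $M$ is scalar. The closed set $\Gad(F_v)$ contains no scalar except $1$. As $g\to\infty$ in it, any limit of $g$ rescaled to norm about $1$ is nonzero and singular, so is not scalar. By compactness, $N_1(g)\gg\|g\|_v$ outside our neighborhood of $1$. Here $e=1$ works.
\end{proof}

For a pure cusp form $\phi$, define functions on $\CG$ and on $\fg_v$ by
\begin{align*}
\theta_n(T)&=\BE_{k\in\Omega}\,\Phi_\phi(a^{-n}k^{-1}Tka^n)=\BE_{k\in\Omega}\,\Phi_{R(ka^n)\phi}(T),\\
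\hat\mu(Y)&=\|\phi\|_2^{-2}\,\BE_{k\in\Omega}\,\Phi_\phi\bigl(\exp\pr(\Ad(k)^{-1}Y)\bigr).
\end{align*}

\begin{lem}
\label{lem:theta}
\begin{enumerate}
\item[(a)] For $T\in\CG$, we have $|\theta_n(T)|\ll\Lambda_n(T_v)^{-\delta}\prod_{v'\ne v}\|T\|_{v'}^{-\delta}$.
\item[(b)] For $T\in\CG^{\{v\}}$ and $Y\in\fg_v$, we have $\theta_n(T\exp(\varpi^{2n}Y))\to\Phi_\phi(T)\hat\mu(Y)$.
\item[(c)] We have $|\hat\mu(Y)|\ll(1+\|Y\|)^{-\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Lemmas~\ref{lem:decay} and \ref{lem:conjugate}. Part (b) follows from \eqref{eq:factor} and \eqref{eq:pr}. For the latter, note that $\exp$ is defined and continuous near any point of $\fn$, since a power of $a$ conjugates that point close to $0$. Part (c) is the limit of (a).
\end{proof}

\subsection{Positivity of the local factor}

\begin{lem}
\label{lem:positive}
There is $m_*=m_*(G)$ as follows. For every flexible $v$ and all pure cusp forms $\phi_1,\dots,\phi_m$ with $m\ge m_*$, one can choose sets $\Omega_1,\dots,\Omega_m$ so that the corresponding functions satisfy $\int_{\fg_v}\prod_i\hat\mu_i(Y)\,dY>0$.
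\end{lem}

\subsubsection*{Idea of Proof:}
The integral is the density at $0$ of a convolution of measures carried by nilpotent orbits. Some of the factors make the density continuous, and the others move $0$ into the set where it is positive.

\begin{proof}
By Bochner's theorem, $Y\mapsto\Phi_{\phi_i}(\exp Y)/\|\phi_i\|_2^2$ is the Fourier transform of a probability measure $\nu_i$ on $\fn^*$. By decay, its support contains some $\xi_i\ne0$. Embed $\fn^*$ in $\fg_v^*$ using $\pr$. Then $\hat\mu_i$ is the Fourier transform of the law $\mu_i$ of $\Ad^*(k)\xi$, where $k\in\Omega_i$ is uniform and $\xi$ has law $\nu_i$. The support of $\mu_i$ contains $\Ad^*(k)\xi_i$ for every interior point $k$ of $\Omega_i$.

Put $O_i=\Ad^*(G_v)\xi_i\cup\{0\}$. The action of $\alpha^\vee$ shows that $O_i$ is stable under multiplication by squares, and that the orbit is dense in $O_i$. We claim that the sum of any $D\cdot5^D$ of the sets $O_i$ is all of $\fg_v^*$.

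First, among any $5^D$ of the sets there is a relation $\sum z_i^2\xi_i'=0$, with nonzero $\xi_i'\in O_i$ and scalars $z_i$ not all zero. If $v$ is not real, every diagonal quadratic form in five variables has a nontrivial zero. So we can kill one coordinate by combining the vectors in groups of five, and repeat $D$ times. If $v$ is real, it is not Hermitian, so a maximal compact subgroup fixes no nonzero vector of $\fg_v^*$. The orbit of $\xi_i$ under that subgroup then has barycenter $0$. B\'ar\'any's colorful Carath\'eodory theorem \cite{barany} states that, given $D+1$ subsets of $\mathbb R^D$ each having $0$ in its convex hull, one can pick a point from each so that $0$ is in the convex hull of the chosen points. This gives the relation.

Suppose $z_j\ne0$ in the relation. Then $O_j$ contains $z^2\xi_j'$ for every $z$, and the sum of the other sets contains $-z^2\xi_j'$ for every $z$. Every scalar is a difference of two squares, so the full sum contains the line through $\xi_j'$. It also contains all conjugates of this line, and these span $\fg_v^*$. From $D$ such groups of sets we can choose $D$ independent lines. This proves the claim.

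Set aside $D\cdot5^D$ indices, and choose $\Omega_i$ arbitrarily for the others. If $m_*$ is large, Lemma~\ref{lem:theta}(c) shows that the convolution of the other $\mu_i$ has integrable Fourier transform. It therefore has a continuous density $p\ge0$, which is not identically zero. By the claim, we can choose $\Omega_i$ for the indices set aside so that the convolution $\mu''$ of their measures has support meeting the open set $\{\xi:p(-\xi)>0\}$. The integral in the lemma is a positive multiple of $\int p(-\xi)\,d\mu''(\xi)>0$.
\end{proof}

We enlarge $m_*$ so that the $m_*$-th powers of the majorants $\|T\|^{-\delta}$ and $(1+\|Y\|)^{-\delta}$ occurring in this paper are integrable, and so that $\delta m_*>D$ for their exponents.

\section{The Base Case: One Place}
\label{sec:one}

Fix, in terms of $G$ alone, a place $w$ with $F_w=\BQ_\ell$ at which $G$ splits, with $\ell$ large. Write $\CG^w=\CG^{\{w\}}$. We may assume that our basis spans the Lie algebra $L$ of a split model over $\BZ_\ell$. Let $K=G(\BZ_\ell)$ and let $K_r$ be its principal congruence subgroup of level $\ell^r$. For $r\ge1$, the map $\exp:\ell^rL\to K_r$ is a measure preserving bijection with $\|\Ad(\exp Y)-1\|_w=\|Y\|$. Moreover, $\Ad$ identifies $K_r$ with $\{g\in\Gad(\BQ_\ell):\|g-1\|_w\le\ell^{-r}\}$. We use Section~\ref{sec:local} with $v=w$, $\varpi=\ell$ and a split torus of the model. Thus $\|a^{\pm n}\|_w=\ell^{2n}$ and $a^{-n}K_{2n+r}a^n\subset K_r$.

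The aim of this section is the following.

\begin{prop}
\label{prop:base}
There is $m_0=m_0(G)\ge m_*$ as follows. Let $\phi_1,\dots,\phi_m$ be pure cusp forms with $m\ge m_0$. If $\int_X\prod_iR(g_i)\phi_i=0$ for all $g_i\in G_w$, then $\int_{\CG^w}\prod_i\Phi_{\phi_i}(T)\,dT=0$.
\end{prop}

We scale all cusp forms in this section so that $|\phi|\le1$. Fix a symmetric compact neighborhood $\mathcal O$ of the identity in $G(\BA^w)$, the adelic group away from $w$. Let $\CX\subset X$ be the image of $\mathcal OK$.

\subsection{Kernels near the diagonal}
Say that a function on $X$ has {\bf size} at most $M$ if it and its first archimedean derivatives are bounded by $M$, and it is invariant under a principal congruence subgroup of level $N\le M$. Conjugation by $T\in\CG$ is given by fixed polynomials in the entries of its image in $\Gad(\BA)$. Hence $R(T)\phi$ has size $\ll\|T\|^A$ for a cusp form $\phi$.

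\begin{lem}
\label{lem:equi}
If $f$ has size at most $M$, $\hgt(x)\le M$ and $\ell^s\le M$, then
\[
\BE_{k\in K_s}f(xka^n)=\int_Xf+O(M^A\ell^{-\delta n}).
\]
\end{lem}

\begin{proof}
We may assume $\int f=0$. Let $h(x)$ be the left side. The $K$-spans of $f$ and $h$ have dimension $\ll M^A$. Since $\|h\|_2^2=\langle R(a^n)f,h\rangle$, Theorem~\ref{thm:tau}(b) gives $\|h\|_2\ll M^A\ell^{-\delta n}$.

The function $h$ has size $\ll M^A$. If $|h(x)|=\lambda$, then $|h|\ge\lambda/2$ on $xV$, for a bounded neighborhood $V$ of the identity of volume $\gg(\lambda/M^A)^{A}$. By \eqref{eq:count}, the map $V\to xV$ has fibers of size $\ll M^A$. Thus a fixed power of $\lambda$ is $\ll M^A\|h\|_2^2$, which proves the lemma.
\end{proof}

For a pure cusp form $\phi$ and a compact open set $\Omega\subset G_w$, define
\[
b_n(y,x)=\BE_{k\in\Omega}\,\phi(yka^n)\overline{\phi(xka^n)} .
\]
This average is a finite sum. So, as a function of $y$, it is a linear combination of $G_w$-translates of $\phi$. It satisfies $|b_n|\le1$, and its archimedean derivatives are bounded independently of $n$.

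\begin{lem}
\label{lem:near}
There is $c=c(G)\in(0,\frac12)$ as follows. Let $x\in\CX$, let $T\in\CG^w$ with $\|T\|\le\ell^{cn}$, and let $u\in K_{2n-j}$ with $0\le j\le cn$. Then
\[
b_n(xTu,x)=\theta_n(Tu)+O(\ell^{-\delta n}),\qquad
|b_n(xTu,x)|\ll\|T\|^{-\delta}\Lambda_n(u)^{-\delta}.
\]
\end{lem}

\begin{proof}
Put $g_k=a^{-n}k^{-1}uka^n$, so that $xTuka^n=xka^nTg_k$. Write $k^{-1}uk=\exp Y$ with $\|Y\|\ll\ell^{j-2n}$. Conjugating $\Ad(\exp Y)=1+\ad Y+O(\|Y\|^2)$ by $a^n$ gives $\|g_k\|\ll\ell^{2j}$.

Let $s=j+C$, with $C$ a large constant depending on $\phi$ and $\Omega$. We have $[K_r,K_s]\subset K_{r+s}$. So as $k$ runs over a coset $k_0K_s\subset\Omega$, the element $g_k$ changes only by right multiplication by elements fixing $\phi$. The average over this coset is therefore $\BE_{k\in K_s}f(xk_0ka^n)$, where $f=\overline\phi\cdot R(Tg_{k_0})\phi$. This function has size $\ll(\ell^j\|T\|)^A$ and integral $\Phi_\phi(Tg_{k_0})$. Lemma~\ref{lem:equi} gives the first claim when $c$ is small. The second follows from the first and Lemma~\ref{lem:theta}(a), since $\|T\|\Lambda_n(u)\ll\ell^n$.
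\end{proof}

\subsection{Multiplying over scales}
In this subsection and the next we take $\Omega=K$, so that $b_n(yk,xk)=b_n(y,x)$ for $k\in K$.

\begin{lem}
\label{lem:layer}
Let $x\in\CX$, $y\in X$ and $0<\rho<1$. The set
\[
\{u\in K_{2n-\lfloor cn\rfloor}:|b_n(yu,x)|\ge\rho\}
\]
meets $\ll\rho^{-A}$ cosets of $K_{2n}$.
\end{lem}

\begin{proof}
Let $e_y\in L^2(K)$ be the function $k\mapsto\phi(yka^n)$, which has norm at most $1$. Then $b_n(yu,x)=\langle e_y,e_{xu^{-1}}\rangle$. The set $\CX$ is stable under $K$. So Lemma~\ref{lem:near} gives $C$ such that
\[
|\langle e_{xu_1^{-1}},e_{xu_2^{-1}}\rangle|\le\rho^2/2\quad\text{whenever}\quad\Lambda_n(u_2u_1^{-1})\ge C\rho^{-A}.
\]
Suppose $u_1,\dots,u_M$ lie in our set and are pairwise separated in this sense. For suitable complex numbers $z_i$ of modulus one,
\[
M\rho\le\Bigl\|\sum_iz_ie_{xu_i^{-1}}\Bigr\|\le(M+M^2\rho^2/2)^{1/2}.
\]
Hence $M\le2\rho^{-2}$. A maximal separated family thus covers the set by at most $2\rho^{-2}$ balls, each meeting $\ll\rho^{-A}$ cosets of $K_{2n}$.
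\end{proof}

Given $J$ pure cusp forms, with kernels $b^{(1)},\dots,b^{(J)}$, put
\[
n_i=\lceil(1-c/4)^{i-1}n\rceil,\qquad P(y,x)=\prod_{i=1}^Jb^{(i)}_{n_i}(y,x).
\]

\begin{lem}
\label{lem:sparse}
For every $\eta>0$ there are $J$ and $\epsilon\in(0,\eta)$, depending only on $G$ and $\eta$, as follows. Put $\rho=\ell^{-\epsilon n}$. For any $J$ pure cusp forms, all large $n$, and all $x\in\CX$ and $y\in X$:
\begin{enumerate}
\item[(a)] the set $\{k\in K:|P(yk,x)|\ge\rho/2\}$ meets at most $\ell^{\eta n}$ cosets of $K_{2n}$;
\item[(b)] if $|P(y,x)|\ge\rho$, then $\hgt(y)\le\ell^{\eta n}$.
\end{enumerate}
\end{lem}

\begin{proof}
Each factor of $P$ is bounded by $1$, so each is at least $\rho/2$ in modulus on the set in (a). For large $n$ we have $2n_{i+1}\ge2n_i-\lfloor cn_i\rfloor$. By Lemma~\ref{lem:layer}, within any coset of $K_{2n_{i+1}}$ the set meets $\ll\rho^{-A}$ cosets of $K_{2n_i}$. In total it meets $\ll\ell^{2Dn_J}\rho^{-AJ}$ cosets of $K_{2n}$.

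In (b), we have $|\phi(yka^{n_J})|\ge\rho$ for the last form $\phi$ and some $k\in K$. By rapid decay, $\hgt(y)\ll\ell^{2n_J}/\rho$. Now choose $J$ large, and then $\epsilon$ small.
\end{proof}

\subsection{A closing lemma}
For $\gamma\in G(F)$, write $\gamma=\gamma_w\gamma^w$ with $\gamma_w\in G_w$ and $\gamma^w\in G(\BA^w)$. In $X$, the points $\gamma_w$ and $(\gamma^w)^{-1}$ coincide.

\begin{lem}
\label{lem:test}
There are an integer $A_0\ge1$ and $\delta_0>0$ as follows. For large $s$ and $t=A_0s$, there is a finite family $\mathcal T$ of elements $\gamma\in G(F)$, with $\gamma^w\in\mathcal O$ and $\gamma_w\in Ka^tK$, such that any proper subspace of $\End\fg$ contains $\Ad\gamma$ for a proportion $\ll\ell^{-\delta_0s}$ of the family.
\end{lem}

\begin{proof}
Fix a nonzero smooth function $\beta\ge0$ supported in $\mathcal O$. Given $k,k'\in K$, let $f$ be the sum over $G(F)$ of the left translates of $\beta\otimes1_{k'^{-1}K_s}$. It has size $\ll\ell^s$ and integral $\gg\ell^{-Ds}$. If $A_0$ is large, Lemma~\ref{lem:equi} shows that $f(kk_1a^t)>0$ for some $k_1\in K_s$. This gives $\gamma\in G(F)$ with $\gamma^w\in\mathcal O$ and $\gamma_w\in kK_sa^tK_sk'$. Choose one such $\gamma$ for each element of $(K/K_s)^2$.

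Let $\pr^-$ be the projection onto the lowest root space. For every representative $(k,k')$ of the index of $\gamma$,
\[
\ell^{2t}\Ad(\gamma_w)\equiv\Ad(k)\pr^-\Ad(k')\pmod{\ell^s}.
\]
By absolute irreducibility of $\fg$, the matrices on the right span $\End\fg_w$. So for a linear form $\lambda$ of norm one, the function $\lambda(\Ad(k)\pr^-\Ad(k'))$ has supremum $\gg1$ on $K\times K$. If $\lambda(\Ad\gamma)=0$, this function is $O(\ell^{-s})$ on the coset indexing $\gamma$. Now apply Lemma~\ref{lem:sublevel}.
\end{proof}

For a small parameter $\sigma>0$, put $s=\lfloor\sigma n\rfloor$ and $t=A_0s$, and define
\[
Q(y)=\BE_{\gamma\in\mathcal T}\,P(y\gamma_w,\gamma_w).
\]
Then $|Q|\le1$, and $Q$ is a linear combination of products of $G_w$-translates of the $J$ given forms.

\begin{lem}
\label{lem:closing}
There is an integer $A_1=A_1(G)$ as follows. For every sufficiently small $\sigma$, one can choose $J$ and $\epsilon>0$, depending only on $G$ and $\sigma$, so that for any $J$ pure cusp forms and all large $n$, we have $|Q|\le2\ell^{-\epsilon n}$ outside the image in $X$ of
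\[
\CN=\{Tu:T\in\CG^w,\ \|T\|\le\ell^{A_1t},\ u\in K_{2n-A_1t}\}.
\]
\end{lem}

\subsubsection*{Idea of Proof:}
If $Q(y)$ is large, then many of the points $y\gamma_w$ lie in the sparse set of Lemma~\ref{lem:sparse}, so many of them nearly coincide. Each coincidence is a linear congruence for $\Ad y$ with rational coefficients of small height. There are enough congruences to solve for $\Ad y$.

\begin{proof}
Take $J$, $\epsilon$ and $\rho$ from Lemma~\ref{lem:sparse}, for a value $\eta\le\sigma/2$ to be chosen. No exponent $A$ below depends on $\sigma$ or $\eta$. Suppose $|Q(y)|>2\rho$. Then $|P(y\gamma_w,\gamma_w)|\ge\rho$ for a proportion at least $\rho$ of the family $\mathcal T$. For these $\gamma$ we have $\hgt(y\gamma_w)\le\ell^{\eta n}$. In particular, $y$ has a representative $y\in G(\BA)$ with $\|y\|\le\ell^{3t}$.

\smallskip\noindent
{\sf Step 1: pigeonholing.}
Let $V\subset G(\BA^w)$ be the product of a fixed compact open subgroup fixing the forms and an archimedean ball of radius a small constant times $\rho$. We arrange that $P$ changes by at most $\rho/2$ when both arguments move by elements of $V$. By \eqref{eq:volume}, the set $\{\hgt\le\ell^{\eta n}\}$ is covered by $\ll\ell^{A\eta n}$ sets $y_0KV$ with $\|y_0\|\ll\ell^{\eta n}$. The points $\gamma_w=(\gamma^w)^{-1}$ of $X$ are covered by $\ll\ell^{A\eta n}$ sets $x_0V$ with $x_0\in\CX$.

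If $y\gamma_w\in y_0kV$ and $\gamma_w\in x_0V$, then $|P(y_0k,x_0)|\ge\rho/2$. By Lemma~\ref{lem:sparse}(a), this leaves at most $\ell^{\eta n}$ possibilities for $kK_{2n}$. Hence there is $y_1\in G(\BA)$ with $\|y_1\|\ll\ell^{\eta n}$ such that
\begin{equation}
\label{eq:return}
y\gamma_w\in G(F)\,y_1VK_{2n}
\end{equation}
for a proportion $\gg\ell^{-A_2\eta n}$ of $\mathcal T$, where $A_2=A_2(G)$. Choose $\eta$ with $A_2\eta<\delta_0\sigma$. By Lemma~\ref{lem:test}, the matrices $\Ad\gamma$ for which \eqref{eq:return} holds span $\End\fg$.

\smallskip\noindent
{\sf Step 2: solving the congruences.}
Let $\kappa$ and $\kappa_1$ be the images of $y$ and $y_1$ in $\Gad(F_w)$. The element $\gamma'\in G(F)$ implicit in \eqref{eq:return} has $\|\gamma'\|\le\ell^{At}$, and
\[
\|\kappa\Ad(\gamma)\kappa_1^{-1}-\Ad\gamma'\|_w\le\ell^{At-2n}.
\]
Call an element of $F_w$ \emph{nearly rational} if it is within $\ell^{At-2n}$ of an element of $F$ of height at most $\ell^{At}$. For small $\sigma$, this property survives a bounded number of sums, products, and divisions by nearly rational numbers of absolute value at least $\ell^{-At}$, at the cost of increasing $A$.

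By Cramer's rule, each elementary matrix is a combination of $D^2$ of our matrices $\Ad\gamma$, with coefficients of height at most $\ell^{At}$. So the product of any entry of $\kappa$ with any entry of $\kappa_1^{-1}$ is nearly rational. Pick an entry $\lambda$ of $\kappa_1^{-1}$ with $|\lambda|_w\ge1$. Then $\lambda\kappa$ has nearly rational entries. For basis vectors $Y_1,Y_2$ with $[Y_1,Y_2]\ne0$,
\[
[\lambda\kappa Y_1,\lambda\kappa Y_2]=\lambda\cdot(\lambda\kappa)[Y_1,Y_2].
\]
The vector $(\lambda\kappa)[Y_1,Y_2]$ has norm at least $\ell^{-At}$. Hence $\lambda$ is nearly rational, and so are the entries of $\kappa$.

\smallskip\noindent
{\sf Step 3: conclusion.}
We have found a matrix $\tau$ over $F$, with entries of height at most $\ell^{At}$, such that $\|\tau-\kappa\|_w\le\ell^{At-2n}$. Each of a fixed set of defining equations of $\Gad$ takes a value at $\tau$ of height at most $\ell^{At}$ and of absolute value at most $\ell^{At-2n}$ at $w$. For small $\sigma$, \eqref{eq:liouville} forces these values to vanish. So $\tau\in\Gad(F)$, and $\tau^{-1}\kappa=\Ad u$ for some $u\in K_{2n-At}$. Then $T=\tau^{-1}yu^{-1}$ lies in $\CG^w$ and has $\|T\|\le\ell^{At}$. Finally, $y=Tu$ in $X=\Gad(F)\backslash\CG$.
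\end{proof}

\subsection{Proof of Proposition~\ref{prop:base}}
For small $\sigma$, the set $\CN$ injects into $X$. Indeed, suppose $\tau Tu=T'u'$ with $\tau\in\Gad(F)$. Then $\|\tau\|\le\ell^{At}$ and $\|\tau-1\|_w\le\ell^{A_1t-2n}$, so $\tau=1$ by \eqref{eq:liouville}. Fix $\sigma$ small enough for this and for Lemma~\ref{lem:closing}, and so that $(A_1+4)t\le cn$. This fixes $J$ and $\epsilon$. Choose an integer $q$ with $q\epsilon>4D$, and put $m_0=qJ+m_*$.

Divide the indices into $q$ blocks of size $J$ and a remaining set $I$, so that $|I|\ge m_*$. Let $Q_1,\dots,Q_q$ be the functions attached to the blocks. For $i\in I$, choose $\Omega_i$ by Lemma~\ref{lem:positive} and let $b^{(i)}$ be the resulting kernel. Put $N=n+2t\le2n$ and
\[
\mathcal B(y)=\prod_{r=1}^qQ_r(y)\prod_{i\in I}b^{(i)}_N(y,1).
\]
This is a linear combination of functions $\prod_{i=1}^mR(g_i)\phi_i$ with $g_i\in G_w$. By hypothesis, $\int_X\mathcal B=0$.

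Outside the image of $\CN$ we have $|\mathcal B|\ll\ell^{-q\epsilon n}=o(\ell^{-2DN})$. On $\CN$, Haar measure is a product $dT\,du$. Substituting $u=\exp(\ell^{2N}Y)$ gives
\begin{equation}
\label{eq:limit}
\iint\mathcal B\bigl(T\exp(\ell^{2N}Y)\bigr)\,dT\,dY\longrightarrow0,
\end{equation}
where the integral is over $\|T\|\le\ell^{A_1t}$ and $\|Y\|\le\ell^{(A_1+4)t}$. These regions exhaust $\CG^w\times\fg_w$, and Lemma~\ref{lem:near} applies to $b_N^{(i)}$ throughout them. So the integrand is $\ll(\|T\|(1+\|Y\|))^{-\delta m_*}$, which is integrable.

Now fix $T$ and $Y$. By Lemmas~\ref{lem:near} and \ref{lem:theta}(b), the factor indexed by $i\in I$ tends to $\Phi_{\phi_i}(T)\hat\mu_i(Y)$. Each $Q_r$ is invariant under $K_{2n+2t+C}$ for a constant $C$, and this group contains $\exp(\ell^{2N}Y)$ for large $n$. So the factor $Q_r$ takes the value $Q_r(T)$. We have $T\gamma_w=\gamma_wT$, and the point $\gamma_w$ lies in $\CX$. Lemma~\ref{lem:near} with $u=1$ thus shows that $Q_r(T)$ tends to the product of $\Phi_{\phi_i}(T)$ over its block. By dominated convergence, \eqref{eq:limit} becomes
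\[
\int_{\CG^w}\prod_{i=1}^m\Phi_{\phi_i}(T)\,dT\cdot\int_{\fg_w}\prod_{i\in I}\hat\mu_i(Y)\,dY=0 .
\]
The second factor is positive, so the first vanishes. \qed

\section{Adding Places}
\label{sec:adding}

For a set $S$ of places, write
\[
I_S(\phi_1,\dots,\phi_m)=\int_{\CG^S}\prod_{i=1}^m\Phi_{\phi_i}(T)\,dT .
\]

\subsection{The inductive step}

\begin{lem}
\label{lem:add}
Let $S$ be finite, let $v\notin S$ be flexible, and let $\phi_1,\dots,\phi_m$ be pure cusp forms with $m\ge m_*$. If $I_S(R(g_1)\phi_1,\dots,R(g_m)\phi_m)=0$ for all $g_i\in G_v$, then $I_{S\cup\{v\}}(\phi_1,\dots,\phi_m)=0$.
\end{lem}

\begin{proof}
Use Section~\ref{sec:local} at $v$, with the sets $\Omega_i$ of Lemma~\ref{lem:positive}. Averaging the hypothesis over $g_i=k_ia^n$ with $k_i\in\Omega_i$ gives
\[
\int_{\CG^S}\prod_i\theta_{i,n}(T)\,dT=0 .
\]
Fix a small $r>0$. Where $\|T_v-1\|_v\ge r$, we have $\Lambda_n(T_v)\gg|\varpi|^{-2n}\|T\|_v$. By Lemma~\ref{lem:theta}(a), this region contributes $O(|\varpi|^{2n\delta m})=o(|\varpi|^{2nD})$.

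In the remaining region we can write $T=T'\exp(\varpi^{2n}Y)$ uniquely, with $T'\in\CG^{S\cup\{v\}}$ and $\varpi^{2n}Y$ small. Haar measure is $|\varpi|^{2nD}\,dT'\,dY$ times a continuous positive function of $\varpi^{2n}Y$. Divide by $|\varpi|^{2nD}$ and let $n\to\infty$. Lemma~\ref{lem:theta} and dominated convergence give
\[
I_{S\cup\{v\}}(\phi_1,\dots,\phi_m)\int_{\fg_v}\prod_i\hat\mu_i(Y)\,dY=0 .
\]
The last integral is positive.
\end{proof}

\subsection{Main theorem for all simple groups}
The next statement needs no hypothesis on the center.

\begin{thm}
\label{thm:general}
Let $\phi_1,\dots,\phi_m$ be pure cusp forms with $m\ge m_0$, and suppose $I_\CF(\phi_1,\dots,\phi_m)\ne0$. Then there are $g_1,\dots,g_m$ in the group generated by the $G_v$ with $v$ flexible such that
\[
\int_X\prod_iR(g_i)\phi_i\ne0 .
\]
\end{thm}

\begin{proof}
Suppose all these integrals vanish. This assumption is preserved when the $\phi_i$ are translated at flexible places. By Proposition~\ref{prop:base} and induction using Lemma~\ref{lem:add}, we get $I_S(\phi_1,\dots,\phi_m)=0$ for every finite set $S$ with $w\in S\subset\CF$.

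Let $S_0$ consist of $w$ and the flexible archimedean places. Choose a compact open subgroup $\prod U_v\subset G(\BA_f)$ fixing all the $\phi_i$. For $S_0\subset S\subset\CF$, finite or not, put
\[
\mathcal H_S=\{T\in\CG^{S_0}:T_v\in\Ad U_v\text{ for }v\in S\setminus S_0\}=\CG^S\cdot\prod_{v\in S\setminus S_0}U_v .
\]
This is an open subgroup of $\CG^{S_0}$. The function $\prod_i\Phi_{\phi_i}$ is integrable on $\CG^{S_0}$ and invariant under $\prod U_v$. So its integral over $\mathcal H_S$ converges, and is a positive multiple of $I_S$. As the finite set $S$ increases to $\CF$, the groups $\mathcal H_S$ decrease to $\mathcal H_\CF$. Dominated convergence gives $I_\CF=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose smooth pure tensors $\phi_i\in\pi_i$ with components $e_{i,v}$ at the rigid places. By Lemma~\ref{lem:center}, the group $\CG^\CF$ is the image of $Z(\BA)\prod_{v\ \mathrm{rigid}}G_v$. By (i), the function $\prod_i\Phi_{\phi_i}$ is invariant under $Z(\BA)$. Hence $I_\CF(\phi_1,\dots,\phi_m)$ is a positive multiple of the product of the local integrals in (ii), and is nonzero. Now apply Theorem~\ref{thm:general}.
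\end{proof}

\section{Rings of Modular Forms}
\label{sec:modular}

We return to the setting of Theorem~\ref{thm:modular}. Let $G_h$ be the product of the Hermitian factors, and let $K_h\subset G_h$ be a maximal compact subgroup. Thus $\mathcal D=G_h/K_h$ is a bounded symmetric domain, and a weight is a character $\chi$ of $K_h$. By strong approximation, modular forms of all levels are functions on $X$, and $\langle f\rangle$ is the span of the $G(\BA_f)$-translates of $f$. A nonconstant cusp form generates a nontrivial unitary lowest weight module at each Hermitian place. It therefore has positive weight at each such place, and mean zero. All flexible places are now finite.

\subsection{Generators}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
Put $\chi=\prod\chi_i$, $\omega=\prod\omega_i$ and $W=\langle f_1\rangle\cdots\langle f_m\rangle$. The space $S_\chi(\omega)$ is an admissible unitary $G(\BA_f)$-module, and $W$ is a submodule. If $W$ is proper, some irreducible submodule is orthogonal to it. Choose a nonzero pure tensor $\Psi$ in that submodule. Similarly, choose a nonzero pure tensor $\phi_i$ in an irreducible submodule of $\langle f_i\rangle$.

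Then $\phi_1,\dots,\phi_m,\overline\Psi$ are pure cusp forms, and any product of their $G(\BA_f)$-translates has integral zero. Theorem~\ref{thm:general} gives $I_\CF(\phi_1,\dots,\phi_m,\overline\Psi)=0$. The integrand is invariant under $\CZ$, so Lemma~\ref{lem:center} yields
\begin{equation}
\label{eq:holo}
\int_{G_h}\Bigl(\prod_i\Phi_{\phi_i}(g)\Bigr)\overline{\Phi_\Psi(g)}\,dg=0 .
\end{equation}

Both $\prod_i\Phi_{\phi_i}$ and $\Phi_\Psi$ are holomorphic of weight $\chi$ on $G_h$, and both transform by $\chi$ under left translation by $K_h$. In the bounded realization of $\mathcal D$, such functions correspond to $K_h$-invariant holomorphic functions, which are constant. So the two functions are proportional. Both are positive at the identity, so the integrand in \eqref{eq:holo} is a positive multiple of $|\Phi_\Psi|^2$. This is a contradiction.
\end{proof}

\subsection{Relations}

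\begin{proof}[Proof of Corollary~\ref{cor:relations}]
Put $V=\langle f\rangle$ and $d=\dim_\BC\mathcal D$. Let $\mathcal M$ be the graded ring whose degree $j$ part consists of all modular forms of weight $\chi^j$. We first bound $\Tor_p^{\Sym V}(\mathcal M,\BC)$.

Every $G(\BA_f)$-orbit in $X$ is dense, by real approximation. So the translates of $f$ have no common zero, and by compactness finitely many of them have none. For every sufficiently small compact open $U\subset G(\BA_f)$, the space $V^U$ is thus a basepoint-free system of sections of an ample line bundle $\mathcal L$ on the smooth projective quotient $Y_U$ of level $U$.

The weights of $f$ are positive integers, and the weight of the canonical bundle depends only on $G$. Hence there is $j_0=j_0(G)$ such that $\mathcal L^j\otimes K_{Y_U}^{-1}$ is ample for $j\ge j_0$. By Kodaira vanishing, $\mathcal M^U=\bigoplus_jH^0(Y_U,\mathcal L^j)$ has Castelnuovo--Mumford regularity at most $j_0+d$ over $\Sym V^U$. Koszul homology commutes with the direct limit over $U$. So $\Tor_p^{\Sym V}(\mathcal M,\BC)$ vanishes in degrees above $p+j_0+d$.

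The same bound holds for $\mathcal M'=\bigoplus_jS_{\chi^j}(\omega^j)$, since averaging over $\CZ$ exhibits it as a direct summand of the $\Sym V$-module $\mathcal M$. Let $\mathcal A\subset\mathcal M'$ be the image of $\Sym V$. By Theorem~\ref{thm:modular}, the quotient $\mathcal M'/\mathcal A$ lies in degrees below $m_0$. Its Koszul complex shows that $\Tor_{p+1}(\mathcal M'/\mathcal A,\BC)$ vanishes in degrees above $p+m_0$. By the long exact sequence, $\Tor_p(\mathcal A,\BC)$ vanishes in degrees above $p+\max(m_0,j_0+d)$. The case $p=1$ proves the corollary, with $m_1=1+\max(m_0,j_0+d)$.
\end{proof}

\section{Further Research}
\label{sec:further}

\begin{enumerate}
\item We have not computed $m_0$, and the proof would give a large value.
\begin{question}
What is the least possible $m_0$? For groups of type $A_1$, does Theorem~\ref{thm:main} hold with $m_0=4$?
\end{question}

\item The translates in Theorem~\ref{thm:modular} may have much higher level than the form being represented.
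\begin{question}
Can every form of level $N$ be written using translates whose level is bounded by a fixed power of $N$?
\end{question}

\item The bounds of \cite{vzb,lrz} come from algebraic geometry, whereas our argument depends on unitarity.
\begin{question}
Does Theorem~\ref{thm:modular} hold for modular forms modulo $p$? Does the bound on relations in Corollary~\ref{cor:relations} extend to noncompact Shimura varieties?
\end{question}
\end{enumerate}

\end{document}
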